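\documentclass[reqno,oneside,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{times,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{rbc}{Relative Bogomolov Conjecture}

\def\C{\mathbf{C}}
\def\R{\mathbf{R}}
\def\Q{\mathbf{Q}}
\def\Z{\mathbf{Z}}
\def\PP{\mathbf{P}}
\def\bk{\mathbf{k}}
\def\Qb{\overline{\mathbf{Q}}}
\def\Kb{\overline{K}}
\def\sA{\mathcal{A}}
\def\sX{\mathcal{X}}
\def\sZ{\mathcal{Z}}
\def\sH{\mathcal{H}}
\def\Ag{\mathfrak{A}}
\def\hh{\hat{h}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\trdeg}{trdeg}
\numberwithin{equation}{section}

\begin{document}

\title{Uniform gaps in the relative Bogomolov conjecture}
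\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a uniform form of the geometric Bogomolov conjecture for abelian schemes in characteristic zero, and we show that over $\Qb$ the relative Bogomolov conjecture has at most finitely many primitive exceptions in each degree.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The relative Bogomolov conjecture}

\subsubsection{Abelian schemes and heights}

By a {\bf function field} we mean a field $K=\bk(B)$, where $\bk\supset\Qb$ is algebraically closed and $B$ is a normal projective $\bk$-variety of positive dimension, given with an ample line bundle. These data determine a Weil height $h$ on $\PP^N(\Kb)$, whose zero set is $\PP^N(\bk)$. Over $\Qb$, the letter $h$ stands for the absolute logarithmic height.

Consider an abelian scheme $\sA\to S$ of relative dimension $g$, defined over $\Kb$ or over $\Qb$, with a symmetric and relatively ample line bundle $L$. We write $\hh(x)$ for the N\'eron--Tate height of a point $x$ in its fiber. An irreducible subvariety $X\subset\sA$ is {\bf small} if $\{x\in X \mid \hh(x)<\epsilon\}$ is Zariski dense in $X$ for every $\epsilon>0$. The theorem of Cantat, Gao, Habegger and Xie \cite{CGHX} describes the small subvarieties over $\Kb$ when $S$ is a point. Here $S$ is arbitrary, and we look for an $\epsilon$ which is uniform in $X$ and in $K$.

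Let $\Ag_g$ be the universal principally polarized abelian variety of dimension $g$ with level $3$ structure. We fix, over $\Qb$, a line bundle $L$ as above and an immersion $\Ag_g\subset\PP^N$. The degree of $X\subset\Ag_g$ is that of its closure in $\PP^N$, and its height $h(X)$ is the Weil height of the Chow form of this closure. Over $\Kb$, we have $h(X)=0$ exactly when $X$ is defined over $\bk$.

\subsubsection{Primitive subvarieties}\label{par:primitive}

Let $X\subset \sA$ be irreducible, over an algebraically closed field $E\supset \Qb$. Its generic point is a point $P$ of an abelian variety $A$ over an algebraic closure $\Omega$ of $E(X)$. Given an abelian subvariety $C\subset A$, choose an isogeny from $A/C$ to a principally polarized abelian variety with level structure. The image of $P$ is an $\Omega$-point of $\Ag_{g-\dim C}$. We call its Zariski closure over $E$ a {\bf quotient} of $X$, and denote it by $X_C$. The integer
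\[
\delta(C)=\dim C+\dim X_C
\]
does not depend on the choices. We say that $X\subset\Ag_g$ is {\bf primitive} if $g\geq 1$ and
\begin{itemize}
\item[(P1)] $X$ is {\bf generating}, that is, $\Z P$ is Zariski dense in $A$;
\item[(P2)] $\dim X_C>0$ for every $C\neq A$;
\item[(P3)] $\delta(C)>\dim X$ for every $C\neq 0$.
\end{itemize}
Taking $C=A$ in (P3) gives $\dim X<g$. If $A$ is simple, $X$ is primitive if and only if $P$ has infinite order and $0<\dim X<g$. If $X$ lies in one fiber, it is primitive if and only if $X-X$ generates that fiber and the stabilizer of $X$ is finite. Lemma~\ref{lem:reduction} reduces the study of small subvarieties to the primitive case.

\subsubsection{Uniform gaps}

Our first result concerns function fields.

\begin{thmA}
For all $g,D\geq 1$ there is a constant $c>0$ with the following property. Let $K$ be any function field of characteristic $0$, and let $X\subset\Ag_g$ be a primitive subvariety over $\Kb$ of degree at most $D$. Then
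\[
\bigl\{x\in X(\Kb) \bigm| \hh(x)<c\,(h(x)+h(X))\bigr\}
\]
lies in a hypersurface of degree at most $1/c$ which does not contain $X$.
\end{thmA}

The dependence on $h(X)$ is optimal: cutting $X$ by linear spaces defined over $\bk$ gives a dense set of points with $\hh(x)\ll h(x)\leq h(X)$. None of (P1), (P2), (P3) can be omitted. This is shown, respectively, by the zero section over a non-constant curve of generically simple abelian surfaces, by the division points of a non-torsion point in a simple non-isotrivial fiber, and by a non-isotrivial fiber of $\Ag_1$.

Forgetting the uniformity, we get the next statement. When $S$ is a point, it is Theorem~A of \cite{CGHX} (see Section~\ref{par:corollaries}).

\begin{cor}\label{cor:geometric}
Let $X$ be a small generating subvariety of an abelian scheme $\sA\to S$ defined over $\Kb$. Then $\delta$ attains its minimum at some $C$ for which $X_C$ is defined over $\bk$.
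\end{cor}

Over $\Qb$ there is no field of constants. The expected statement was formulated by Dimitrov, Gao and Habegger \cite[Conjecture 1.2]{DGH2}, extending a conjecture of Zhang \cite{ZhangICM} on curves in simple abelian schemes.

\begin{rbc}
Over $\Qb$, a generating subvariety $X\subset \sA$ with $\dim X<g$ is not small.
\end{rbc}

An equivalent formulation is that no primitive subvariety is small (see Section~\ref{par:corollaries}). We prove this up to a finite set in each degree, with the same uniformity as in Theorem~A.

\begin{thmB}
Let $g,D\geq 1$, and consider the primitive subvarieties $X\subset \Ag_g$ over $\Qb$ of degree at most $D$.
\begin{enumerate}
\item At most finitely many of them are small.
\item There is a constant $c>0$ such that, for each of the others,
\[
\bigl\{x\in X(\Qb) \bigm| \hh(x)<c\,(1+h(x)+h(X))\bigr\}
\]
lies in a hypersurface of degree at most $1/c$ which does not contain $X$.
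\end{enumerate}
\end{thmB}

No condition is placed on the endomorphisms, the monodromy, the reduction, or the field of definition. For instance, Zhang's conjecture holds for all but finitely many curves of each degree in $\Ag_g$, with a uniform bound on the number of points of height less than $c$. Without primitivity, we obtain the following.

\begin{cor}\label{cor:arithmetic}
For all $g,D\geq 1$ there is a finite set of primitive varieties such that every counterexample $X\subset \Ag_g$ of degree at most $D$ to the relative Bogomolov conjecture has a quotient in this set.
\end{cor}

We do not prove that these finite sets are empty, so the full conjecture over $\Qb$ remains open. Our constants are not effective, and the proofs do not apply in positive characteristic.

\subsubsection{Historical note}

After work of Gubler \cite{Gubler} and Yamaki \cite{Yamaki}, the geometric Bogomolov conjecture was settled in characteristic $0$ by Gao and Habegger \cite{GH1} for $\dim B=1$ and in \cite{CGHX} for any $B$. Xie and Yuan \cite{XY} then proved it in all characteristics. Uniform versions over $\Qb$ are due to Dimitrov, Gao and Habegger \cite{DGH1}, K\"uhne \cite{Kuhne1} and Yuan \cite{Yuan} for curves, and to Gao, Ge and K\"uhne \cite{GGK} in general. For function fields see \cite{Yuan}, Hultberg \cite{Hultberg}, who also reports an independent result of Mavraki and Yap, and Lin, Lu and Yap \cite{LLY}. In all these statements $X$ lies in a single abelian variety. Theorems~A and~B extend the gap principle of \cite{GGK}, and its geometric analogue in characteristic $0$, to subvarieties which are not contained in a fiber.

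When $S$ is a point, the relative conjecture is Zhang's theorem \cite{Zhang}. It was proved for fibered products of elliptic families by DeMarco and Mavraki \cite{DM} when $X$ is a curve, and by K\"uhne \cite{Kuhne2} in any dimension. Gao and Habegger \cite{GH2} proved the weaker statement for torsion points, and Ji and Xie \cite{JX} recently obtained a dynamical analogue for split maps of $(\PP^1)^k$.

\subsection{An overview of the proofs}

\subsubsection{Notation}

Varieties are irreducible and quasi-projective. A {\bf marked variety} is a variety $Y$ with an abelian scheme $\sA\to Y$ and a section $P$. A subvariety of an abelian scheme is marked by its tautological section. Smallness, quotients, $\delta$, (P1) and (P2) make sense for marked varieties. We always write $(A,P)$ for the geometric generic fiber. Up to isogeny, $A=A^{t}\times A^{nt}$, where $A^t$ is the $\Omega/E$-trace and $A^{nt}$ has trivial trace.

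A {\bf family} consists of a locally closed subvariety $T$ of a Chow variety of $\PP^N$ over $\Qb$, and a subvariety $\sX\subset\Ag_g\times T$, flat over $T$, whose fiber $X_t$ is geometrically integral with Chow point $t$. It is {\bf primitive} if its geometric generic fiber is primitive. We set
\[
d=\dim X_t,\qquad e=\dim T,\qquad \sX^{[m]}=\sX\times_T\cdots\times_T\sX\quad (m \text{ factors}).
\]
The variety $\sX^{[m]}$ has dimension $md+e$. It is marked by the product of the $m$ abelian schemes coming from its factors, with height $\sum_i\hh(x_i)$.

\subsubsection{The main ingredients}

The {\bf first step} shows that the Betti form of $\sX^{[m]}$ is generically positive when $\sX$ is primitive and $m$ is large. It rests on Gao's formula for the rank of the Betti map \cite{Gao}. The height inequality of \cite{DGH1} then gives Theorem~A. This use of fibered powers comes from \cite{DGH1,Gao,GGK}, where the $m$ points lie on the same abelian variety.

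The {\bf second step} shows that $\sX^{[m]}$ is not small over $\Qb$ when $e\geq 1$. Since our $m$ points lie on different abelian varieties, the difference map of \cite{Zhang,Kuhne1,GGK} is not available. Instead we compare the equidistribution measures of different polarizations, as is done in \cite{DM,Kuhne2} and, in dynamics, in \cite{MS}. If $\sX^{[m]}$ were small, we find that $X_t$ would move, in Betti coordinates, with the same normal speed at all its points. A monodromy argument forces the velocity into the part of the Hodge structure which is constant along $X_t$. Changing the archimedean place forces it into the trace, where a last choice of polarization rules it out. The monodromy argument separates holomorphic from antiholomorphic variables, a device used in \cite{ACZ,Kuhne2}.

\section{The Betti form}

\subsection{The local Betti maps}\label{par:betti}

Let $Y$ be a smooth complex marked variety. Locally, the spaces $H_1(\sA_y;\R)$ are identified with a fixed real vector space $V$, and integration identifies $V$ with $\Lie\sA_y$. A logarithm of $P$ thus gives a real analytic map $\beta$ with values in $V$, the {\bf Betti map}. Its differential defines a map
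\[
\eta\colon T_yY\to \Lie \sA_y
\]
which is independent of the choices. If the period lattice is $\Z^g+Z\Z^g$, with $Z$ in the Siegel half-space, and the logarithm is $z=a+Zb$, then $\beta=(a,b)$ and
\begin{equation}\label{eq:eta}
\eta=da+Z\,db=dz-dZ\,b.
\end{equation}
In particular $\eta$ is $\C$-linear.

Denote by $\langle\cdot,\cdot\rangle$ the hermitian Riemann form of $L$ on $\Lie\sA_y$. The {\bf Betti form} $\omega_L$ is the semi-positive $(1,1)$-form attached to $\langle\eta(\cdot),\eta(\cdot)\rangle$. It is the pull-back by $P$ of a smooth form on $\sA$, and it is multiplied by $\ell^2$ when $P$ is replaced by $\ell P$ (see \cite{Mok} and \cite[Section 2]{CGHX}). We say that $Y$ is {\bf non-degenerate} if $\eta$ is injective at some point, hence on a dense open subset for the euclidean topology. For a singular variety, this refers to the smooth locus.

\begin{thm}[Gao {\cite[Theorem 1.1]{Gao}}]\label{thm:gao}
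If $Y$ is generating, the maximal complex rank of $\eta$ is $\min_C\delta(C)$.
\end{thm}

Thus primitive varieties are non-degenerate. For a generating variety over $\Qb$, non-degeneracy does not depend on the embedding $\Qb\to\C$.

\subsection{Fields of moduli}

Let $E\subset\Omega$ be algebraically closed fields containing $\Qb$, and let $P$ be a point of an abelian variety $A$ over $\Omega$. If abelian varieties are defined over an algebraically closed subfield of $\Omega$, so are their algebraic subgroups, their polarizations and the homomorphisms between them. Hence there is a smallest algebraically closed field $E\langle A,P\rangle\supset E$ over which $(A,P)$ is defined: it is the algebraic closure of the field generated over $E$ by a corresponding point of $\Ag_{\dim A}$.

This field is invariant under isogenies and decreases under quotients. For a product, it is the algebraic closure of the compositum. In the setting of Section~\ref{par:primitive}, still writing $P$ for the image of $P$ in $A/C$, we have
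\[
\dim X_C=\trdeg_E E\langle A/C,P\rangle .
\]
When $E=\Kb$, the variety $X_C$ is defined over $\bk$ if and only if this number equals $\trdeg_\bk \bk\langle A/C,P\rangle$.

\begin{lem}\label{lem:reduction}
Let $X$ be generating. Among the $C$ which minimize $\delta$, choose one of maximal dimension. Then $A/C$ is isogenous to a product $A'\times A''$ such that the quotient $X''$ of $X$ given by $A''$ is a point, and the quotient $X'$ given by $A'$ is primitive if $A'\neq 0$.
\end{lem}

\begin{proof}
Let $A'\subset A/C$ be an abelian subvariety of minimal dimension such that $A''=(A/C)/A'$, with the image of $P$, is defined over $E$. Poincar\'e's reducibility theorem gives the isogeny. For $C'\subset A'$, the pointed abelian varieties $A'/C'$ and $(A/C)/C'$ have the same field of moduli over $E$. So (P2) for $X'$ follows from the minimality of $A'$, and (P3) from the choice of $C$. Property (P1) passes to quotients.
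\end{proof}

\begin{lem}\label{lem:generic}
If a family $\sX\to T$ is not primitive, then no geometric fiber above some dense open subset of $T$ is primitive.
\end{lem}

\begin{proof}
The failure of (P1), (P2) or (P3) for the generic fiber is witnessed by some $C\subset A$, through a relation $\ell P\in C$ with $\ell\geq 1$, or through an upper bound for $\dim X_C$. There is an \'etale morphism $\sX'\to\sX$ over which $C$ extends to an abelian subscheme and the map to $\Ag_{g-\dim C}$ is defined. For $t$ in a dense open set, $\sX'_t$ is non-empty, the relation $\ell P\in C$ persists, and the dimension of the image of $\sX'_t$ is at most its generic value.
\end{proof}

\subsection{Fibered powers}

\begin{pro}\label{pro:nondeg}
Let $\sX\to T$ be a primitive family, and let $m\geq \max(1,2ge)$. Then $\sX^{[m]}$ is generating and non-degenerate.
\end{pro}

\begin{proof}
Let $t$ be the generic point of $T$, let $E$ be an algebraic closure of $\Qb(t)$, and let $X$ be the fiber over $E$. Choose independent generic points $x_1,\dots,x_m$ of $X$ over $E$. Each $x_i$ is a point $P_i$ of an abelian variety $A_i$, and up to isogeny $A_i=A^t\times A_i^{nt}$. For $I\subset\{1,\dots,m\}$, let $\Omega_I$ be the algebraic closure of $E(x_i,\ i\in I)$, and set $A_I=\prod_{i\in I}A_i$ and $P_I=(P_i)_{i\in I}$. Write $(\mathbf A,\mathbf p)$ for the full product.

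If $I$ and $I'$ are disjoint, then $\Omega_I\cap\Omega_{I'}=E$. Hence no two of
\begin{equation}\label{eq:factors}
(A^t)^m,\ A_1^{nt},\ \dots,\ A_m^{nt}
\end{equation}
have a common simple isogeny factor.

Suppose that a homomorphism $\sum_i\varphi_i$ from $\mathbf A$ to a simple abelian variety kills a non-zero multiple of $\mathbf p$. If the target is a factor of $A_i^{nt}$, then $\varphi_j=0$ for $j\neq i$, and $\varphi_i=0$ by (P1). If the target is a factor of $A^t$, then each $\varphi_i(P_i)$ is rational both over $\Omega_{\{i\}}$ and over the field attached to the other indices. So it is rational over $E$, and $\varphi_i=0$ by (P2). This proves that $\sX^{[m]}$ is generating.

Now fix an abelian subvariety $C\subset\mathbf A$. Let $C_I$ be its projection to $A_I$, and set
\[
Q_I=A_I/C_I,\qquad F_I=\Qb\langle Q_I,P_I\rangle,\qquad \Delta(I)=\dim C_I+\trdeg_{\Qb}F_I .
\]
By Theorem~\ref{thm:gao}, we have to prove that $\Delta(\{1,\dots,m\})\geq md+e$.

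Let $I'=I\cup\{i\}$ with $i\notin I$. Let $C'\subset A_i$ be the neutral component of the kernel of $C_{I'}\to C_I$. The image of $A_i$ in $Q_{I'}$ is isogenous to $A_i/C'$. The images of $P_{I'}$ and of $(P_I,0)$ in $Q_{I'}$ are rational over $\Omega_I\langle Q_{I'},P_{I'}\rangle$, hence so is the image of $P_i$. This field therefore contains $E\langle A_i/C',P_i\rangle$, which is independent of $\Omega_I$ over $E$. Since $F_I\subset F_{I'}\cap\Omega_I$, we get $\trdeg_{F_I}F_{I'}\geq \dim X_{C'}$. By (P3),
\begin{equation}\label{eq:increment}
\Delta(I')-\Delta(I)\geq \delta(C')\geq
\begin{cases} d & \text{in all cases},\\ d+1 & \text{if } \dim C_{I'}>\dim C_I.\end{cases}
\end{equation}
Add the indices one at a time, starting from $\Delta(\emptyset)=0$. If $\dim C\geq ge$, then $\dim C_I$ increases at least $e$ times, and we are done.

Assume that $\dim C<ge$. The subvariety $C$ is a product of abelian subvarieties of the factors \eqref{eq:factors}. Let $I$ be the set of indices $i$ for which its component in $A_i^{nt}$ is zero. Then $|I|>ge>\dim C$, so every simple factor of $A_I$ still occurs in $Q_I$. Consequently $A_I$ and the map $A_I\to Q_I$ are defined over $F_I$, and $P_I$ lies in a fiber of this map which is defined over $F_I$ and has dimension $\dim C_I$. This gives
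\begin{equation}\label{eq:DeltaI}
\Delta(I)\geq \trdeg_{\Qb}\Qb(x_i,\ i\in I).
\end{equation}

Adjoin the points $x_i$, $i\in I$, to $\Qb$ one after another. If some step does not lower the transcendence degree of $t$ over the field already obtained, then the new point is independent of $t$ over that field. Its locus $X$, and hence the Chow point $t$, is then defined over the algebraic closure of that field. So $t$ becomes algebraic after at most $e$ steps, and the right-hand side of \eqref{eq:DeltaI} is $|I|d+e$. We conclude by applying \eqref{eq:increment} to the remaining indices.
\end{proof}

\section{The canonical height and the Betti form}

\subsection{Small marked varieties}\label{par:small}

If $\varphi\colon\sA\to\sA'$ is a homomorphism of polarized abelian schemes, then $L^{\otimes a}\otimes\varphi^*L'^{-1}$ is relatively ample for some $a$, so that $\hh_{L'}\circ\varphi\leq a\hh_L$. Thus smallness does not depend on $L$. It is also unchanged by a dominant and generically finite base change. It follows that the quotients of a small variety are small.

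\subsection{The height inequality}

The second assertion below is the height inequality of Dimitrov, Gao and Habegger \cite{DGH1}. We recall their argument, because we need it over all function fields at once and with no additive constant.

\begin{pro}\label{pro:height}
Let $Y\subset\PP^{N'}$ be a non-degenerate marked variety over $\Qb$, of dimension $n\geq 1$. There are a dense open subset $U\subset Y$ and constants $c,c'>0$ such that
\begin{enumerate}
\item $\hh(P(y))\geq c\,h(y)$ for every function field $K$ and every $y\in U(\Kb)$;
\item $\hh(P(y))\geq c\,h(y)-c'$ for every $y\in U(\Qb)$.
\end{enumerate}
\end{pro}

\begin{proof}
All the polynomials used below have coefficients in $\Qb$. The absolute values of a function field are ultrametric and trivial on $\Qb$. So in that case the terms $O(1)$ vanish, and the constants $c_i>0$ do not depend on $K$.

Replace $L$ by a power and shrink $Y$. We may then assume that $Y$ is smooth, that $\sA\subset\PP^r\times Y$ with $L=\mathcal O(1)$ on the fibers, and that $[2]$ is given by quartic forms with regular coefficients and no common zero on $\sA$. The Nullstellensatz and Tate's telescoping sum give
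\begin{equation}\label{eq:tate}
|\hh(z)-h(z)|\leq c_1h(y)+O(1)\qquad\text{for } z\in\sA_y\subset \PP^r.
\end{equation}

Let $\ell$ be a power of $2$. The map $\ell P\colon Y\to\PP^r$ is given by forms of degree at most $c_2\ell^2$. Let $H$ and $H'$ be the hyperplane classes of $\PP^{N'}$ and $\PP^r$ on the closure of its graph. They are nef, and $c_2\ell^2H-H'$ is effective on the normalization. Hence
\[
(H+H')^{n-1}\cdot H\leq c_3\ell^{2n-2}.
\]
Above a relatively compact ball of $Y(\C)$, the sum of the two Fubini--Study forms dominates a positive multiple of the Betti form of $\sA$. Pulling back by $\ell P$, integrating, and using non-degeneracy, we get
\[
(H+H')^n\geq c_4\ell^{2n}.
\]
By Siu's criterion \cite[Theorem 2.2.15]{Laz}, $H+H'-c_5\ell^2H$ is big for a rational number $c_5>0$ independent of $\ell$. Outside the zeros of a non-zero section of a multiple of this class,
\[
h(y)+h(\ell P(y))\geq c_5\ell^2h(y)-O(1).
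\]
With \eqref{eq:tate}, this gives $\ell^2\hh(P(y))\geq (c_5\ell^2-c_1-1)h(y)-O(1)$. It remains to fix a large $\ell$.
\end{proof}

\subsection{Smallness and the Betti form}

A sequence of points is {\bf generic} if each proper closed subset contains only finitely many of its terms.

\begin{thm}[K\"uhne {\cite[Theorem 1]{Kuhne1}}; Yuan and Zhang {\cite[Theorem 6.2.3]{YZ}}]\label{thm:equi}
Let $Y$ be a smooth, geometrically irreducible, non-degenerate marked variety of dimension $n$ over a totally imaginary number field $F$. There is a number $\deg_L(Y)>0$ with the following property. For every generic sequence $(y_j)$ in $Y(\overline F)$ with $\hh_L(P(y_j))\to 0$, and for every embedding $\tau\colon F\to\C$, the Galois orbits of the $y_j$ equidistribute in $Y_\tau(\C)$ towards $\omega_L^n/\deg_L(Y)$.
\end{thm}

It matters for us that $\deg_L(Y)$ does not depend on $\tau$. In \cite{YZ}, it is the geometric self-intersection number of the invariant adelic extension of $L$.

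An endomorphism of $\sA$ is {\bf symmetric} if it is fixed by the Rosati involution, that is, self-adjoint for the Riemann form.

\begin{cor}\label{cor:trace}
Assume moreover that $Y$ is small, and let $b\in\End(\sA)\otimes\Q$ be symmetric. For a point $y\in Y_\tau(\C)$ at which $\eta$ is injective, let $\Pi$ be the orthogonal projection of $\Lie\sA_y$ onto $W=\eta(T_yY)$. Then $\tr(b\Pi)$ depends neither on $y$ nor on $\tau$.
\end{cor}

\begin{proof}
We may assume that $b\in\End(\sA)$. Pulling back the Poincar\'e bundle, we get a symmetric line bundle with Riemann form $2\langle b\,\cdot,\cdot\rangle$. For $\ell$ large, its product $L_\ell$ with $L^{\otimes 2\ell}$ is relatively ample. Since $Y$ is small and has countably many closed subsets, there is a generic sequence along which $\hh_L$ tends to $0$. Then $\hh_{L_\ell}$ tends to $0$ too. Theorem~\ref{thm:equi} gives two expressions for the limit measure, and comparing their continuous densities at $y$ we get
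\[
\det\bigl(\ell+\Pi b|_W\bigr)=2^{-n}\deg_{L_\ell}(Y)/\deg_L(Y).
\]
This holds for all large $\ell$. So the characteristic polynomial of $\Pi b|_W$ is independent of $y$ and $\tau$.
\end{proof}

\section{Monodromy and normal velocity}\label{sec:monodromy}

In this section, $\sX\to T$ is a smooth morphism of smooth complex varieties, and $\sX$ is marked by a principally polarized abelian scheme. We fix a connected fiber $X=X_t$ which is non-degenerate and satisfies (P1) and (P2). We assume that all endomorphisms of the geometric generic fiber $A$ of $\sA|_X$ are defined over $X$.

\subsection{Zariski closure of the monodromy}

Analytic continuation of the Betti map along the loops of $X$ gives a group of affine transformations $\Gamma\subset V\rtimes\Sp(V)$. It is the monodromy group of the admissible variation of mixed Hodge structures
\[
0\to V_\Q\to \mathcal M\to\Q\to 0
\]
attached to the section $P$. Let $G\subset \Sp(V)$ be the neutral component of the Zariski closure of the linear part of $\Gamma$, and let $\mathfrak g$ be its real Lie algebra. We use three classical results.
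\begin{itemize}
\item The group $G$ is semi-simple \cite[Corollaire 4.2.9]{Deligne}.
\item The monodromy invariants of an admissible variation form a constant sub-variation. This is the theorem of the fixed part \cite{Deligne,SZ}.
\item The connected algebraic monodromy group of an admissible variation is a normal subgroup of its generic Mumford--Tate group \cite[Theorem 1]{Andre}.
\end{itemize}
The next lemma is essentially due to Andr\'e \cite{Andre}.

\begin{lem}\label{lem:translations}
The Zariski closure of $\Gamma$ contains $V\rtimes G$.
\end{lem}

\begin{proof}
After a finite \'etale cover, this closure is connected. Its subgroup of translations is a monodromy invariant rational subspace of $V$. By normality it is a Hodge substructure, so it is the homology of an abelian subscheme. Divide by this subscheme. The algebraic monodromy group of $\mathcal M$ is now a quotient of $G$, and we must show that $A=0$.

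By semi-simplicity, $\mathcal M$ has an invariant vector above $1\in\Q$. So its fixed part is a constant extension of $\Q$ by $H_1(A^t;\Q)$, and $\mathcal M$ is the push-out of this extension. This means that a non-zero multiple of $P$ is a constant section of $A^t$. Then (P1) gives $A=A^t$, and (P2) gives $A=0$.
\end{proof}

Let $\sZ$ be the algebra of symmetric elements in the center of $\End(A)\otimes\Q$. It is a product of totally real fields, one for each isotypic factor of $A$. The primitive idempotents $p_\sigma$ of $\sZ\otimes\R$ are indexed by the homomorphisms $\sigma\colon\sZ\to\R$. They are also the primitive central idempotents of $\End(A)\otimes\R$, and they act on $\Lie \sA_x$ as orthogonal projections.

\begin{lem}\label{lem:J}
Let $J$ be the complex structure on $V$ given by a point $x\in X$. There is an element $J_1\in\mathfrak g$ which commutes with $J$ and satisfies:
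\begin{enumerate}
\item $-iJ_1$ is a semi-positive hermitian operator on $\Lie\sA_x$;
\item if $\ker J_1\cap p_\sigma V\neq 0$, the Hodge structure on $p_\sigma V$ is locally constant on $X$.
\end{enumerate}
\end{lem}

\begin{proof}
By normality, the circle $\exp(\R J)$ normalizes $\mathfrak g$. All derivations of $\mathfrak g$ are inner, so $J=J_1+J_0$, where $J_1\in\mathfrak g$ and $J_0$ centralizes $\mathfrak g$. Both terms lie in $\mathfrak{sp}(V)$ and commute with $J$. Hence they are skew-hermitian.

Let $V_\theta\subset V\otimes\C$ be a non-zero eigenspace of $J_0$, with eigenvalue $i\theta$. It is $\mathfrak g$-invariant, so $J_1$ has trace $0$ on it. The eigenvalues of $J_1$ on $V_\theta$ belong to $\{i(1-\theta),-i(1+\theta)\}$. It follows that $|\theta|\leq 1$, and that $J_1$ vanishes on $V_\theta$ if $\theta=\pm1$. Since $\Lie\sA_x$ is isomorphic to the $i$-eigenspace of $J$, this proves (1). It also shows that the complexification of $\ker J_1$ is $V_1\oplus V_{-1}$, so $\ker J_1$ is $G$-invariant.

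Next, $p_\sigma V$ is an isotypic representation of $G$. Indeed, let $\mathcal C$ be the commutant of $G$ in $\End(V_\Q)$. At each point of $X$, the circle acts on the semi-simple algebra $\mathcal C\otimes\R$ by automorphisms, and being connected it fixes the center. So the center of $\mathcal C$ is contained in $\End(A)\otimes\Q$. It is central there, because $\End(A)\subset\mathcal C$. The projections onto the isotypic components of $V$ are therefore sums of some of the $p_\sigma$.

Consequently, if $\ker J_1$ meets $p_\sigma V$ non-trivially, it contains $p_\sigma V$. Then $Jp_\sigma=J_0p_\sigma$ commutes with $G$. By the theorem of the fixed part, applied on a finite cover, $Jp_\sigma$ commutes with the complex structure at every point. Two commuting complex structures which are positive for the same symplectic form are equal. This proves (2).
\end{proof}

\subsection{Velocities of constant length}\label{par:velocity}

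Let $X^+\subset X$ be the dense open set where $\eta$ is injective on $T_xX$, and set $N_x=\eta(T_xX)$. Given $u\in T_tT$ and $x\in X^+$, lift $u$ to a vector $\tilde u\in T_x\sX$. The {\bf normal velocity} $v_u(x)\in\Lie\sA_x$ is the component of $\eta(\tilde u)$ orthogonal to $N_x$. It is independent of the lift, and linear in $u$.

\begin{pro}\label{pro:velocity}
Suppose that $\Vert v_u(x)\Vert$ does not depend on $x\in X^+$. Then $p_\sigma v_u=0$ for every $\sigma$ such that the Hodge structure on $p_\sigma V$ is not locally constant on $X$.
\end{pro}

\begin{proof}
Let $\sH$ be the space of pairs $(Z,z)$ from Section~\ref{par:betti}. The group $V\rtimes\Sp(V)$ acts holomorphically on $\sH$. This action is affine on the Betti coordinates, and it is given by rational formulas in the group element. For a tangent vector $\xi=(\dot Z,\dot z)$ at $(Z,z)$ and a tangent vector $\xi'=(\dot Z',\dot z')$ at $(Z',z')$, set $\zeta=(Z-\overline{Z'})^{-1}(z-\overline{z'})$ and
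\[
\Theta(\xi,\xi')=2i\;{}^t(\dot z-\dot Z\zeta)\,(Z-\overline{Z'})^{-1}\,(\overline{\dot z'}-\overline{\dot Z'}\zeta).
\]
The matrix $Z-\overline{Z'}$ is invertible, because its imaginary part is positive. So $\Theta$ is holomorphic in the first variable and antiholomorphic in the second. When the two base points coincide, \eqref{eq:eta} shows that $\Theta(\xi,\xi')=\langle\eta(\xi),\eta(\xi')\rangle$, up to a fixed positive factor which we normalize to $1$.

Let $y$ be a point of the universal cover $\tilde X$, above $x\in X$. Choose a lift $w_0\in T_x\sX$ of $u$ and a basis $w_1,\dots,w_d$ of $T_xX$. Let $\xi_0,\dots,\xi_d$ be their images under the branch of the period map $(Z,z)$ determined by $y$. Do the same at a second point $y'$. With $\lambda=\Vert v_u\Vert^2$, we claim that
\begin{equation}\label{eq:gram}
\det\bigl(\Theta(\xi_j,\xi'_k)\bigr)_{0\leq j,k\leq d}=\lambda\det\bigl(\Theta(\xi_j,\xi'_k)\bigr)_{1\leq j,k\leq d}.
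\end{equation}
The two sides transform in the same way under changes of the two frames. So their difference is a holomorphic section of a line bundle on the product of $\tilde X$ with its complex conjugate. On the diagonal it vanishes, by Gram's formula on $X^+$ and by continuity elsewhere. Hence it vanishes identically.

Now fix $y$ above $x\in X^+$. Choose the frame so that $n_0=\eta(w_0)$ equals $v_u(x)$ and the vectors $n_j=\eta(w_j)$, $1\leq j\leq d$, are orthonormal. Apply \eqref{eq:gram} to a deck transform of $y$ and to $y$. For every $\gamma\in\Gamma$, we get
\begin{equation}\label{eq:gamma}
\det\bigl(\Theta(\gamma_*\xi_j,\xi_k)\bigr)_{0\leq j,k\leq d}=\lambda\det\bigl(\Theta(\gamma_*\xi_j,\xi_k)\bigr)_{1\leq j,k\leq d}.
\end{equation}
Both sides are rational functions of $\gamma$, whose denominators do not vanish on the real group $V\rtimes\Sp(V)$. By Lemma~\ref{lem:translations}, \eqref{eq:gamma} holds for all $\gamma\in V\rtimes G(\R)$.

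Take $J_1$ as in Lemma~\ref{lem:J}. For $s\in\R$, let $\gamma_s$ be the affine map which fixes $\beta(y)$ and has linear part $\exp(sJ_1)$. Since $J_1$ commutes with $J$, the map $\gamma_s$ fixes the image of $y$ in $\sH$, and \eqref{eq:gamma} becomes
\[
\det\bigl(\langle \exp(sJ_1)n_j,n_k\rangle\bigr)_{0\leq j,k\leq d}=\lambda\det\bigl(\langle \exp(sJ_1)n_j,n_k\rangle\bigr)_{1\leq j,k\leq d}.
\]
At $s=0$, the first matrix is diagonal, with entries $\lambda,1,\dots,1$. Differentiating at $s=0$ therefore gives $\langle J_1n_0,n_0\rangle=0$. By Lemma~\ref{lem:J}(1), $J_1n_0=0$. As $p_\sigma$ commutes with $J_1$, we also have $J_1p_\sigma n_0=0$, and Lemma~\ref{lem:J}(2) concludes the proof.
\end{proof}

\section{Fibered powers are not small}

\begin{pro}\label{pro:notsmall}
Let $\sX\to T$ be a primitive family with $e=\dim T\geq 1$. Then $\sX^{[2ge+4]}$ is not small over $\Qb$.
\end{pro}

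Set $m=2ge+3$, and assume for a contradiction that $\sX^{[m+1]}$ is small. By projection, $\sX^{[m]}$ is small too.

\subsection{Preparation}

Let $A$ be the abelian variety attached to the geometric generic fiber of the family, and define $\sZ$ and the $p_\sigma$ as in Section~\ref{sec:monodromy}. Replacing $T$, and then $\sX$, by varieties which are \'etale over them, we may assume the following.
\begin{itemize}
\item $T$ is smooth, and $\sX\to T$ is smooth with geometrically irreducible fibers.
\item The endomorphisms of $A$ extend to the abelian scheme $\sA\to\sX$.
\item The trace $A^t$ extends to an abelian subscheme of $\sA$ which is pulled back from $T$.
\item These data are defined over a totally imaginary number field $F$ which splits $\sZ$.
\end{itemize}
The two fibered powers remain small. By Proposition~\ref{pro:nondeg}, all powers of exponent at least $2ge$ are non-degenerate.

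Let $\tau\colon F\to\C$ be any embedding. The points of $\sX^{[2ge]}_\tau(\C)$ where $\eta$ is injective project onto a non-empty open subset of $T_\tau(\C)$. Choose $t$ in this subset, generic over $\tau(F)$. Then $X=X_t$ is a base change of the geometric generic fiber, so Section~\ref{sec:monodromy} applies to it.

For $x\in X^+$, let $q_x$ be the hermitian form $u\mapsto\Vert v_u(x)\Vert^2$ on $T_tT$. At a point $(x_1,\dots,x_r)\in (X^+)^r$ of $\sX^{[r]}$, the image of $\eta$ is the orthogonal sum
\begin{equation}\label{eq:image}
N_{x_1}\oplus\cdots\oplus N_{x_r}\oplus\bigl\{(v_u(x_1),\dots,v_u(x_r))\bigm| u\in T_tT\bigr\}.
\end{equation}
So $\eta$ is injective there if and only if $Q=\sum_iq_{x_i}$ is positive definite. By the choice of $t$, some $2ge$ points of $X^+$ give a positive definite sum $Q_0$.

\subsection{The speed is constant}

Apply Corollary~\ref{cor:trace} to $\sX^{[m]}$ and to the projection $b$ onto the first factor of its abelian scheme. By \eqref{eq:image},
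\[
\tr(b\Pi)=d+\tr(Q^{-1}q_{x_1})
\]
takes the same value at all points where $Q$ is positive definite. Exchanging $x_1$ and $x_2$, we obtain $\tr(Q^{-1}(q_{x_1}-q_{x_2}))=0$.

Let $x,y\in X^+$. Use this identity for the triples $(x,y,y)$ and $(x,y,x)$, each followed by the $2ge$ points defining $Q_0$. It says that the function
\[
f(s)=\log\det Q_s,\qquad Q_s=Q_0+s\,q_x+(3-s)\,q_y\quad(1\leq s\leq 2),
\]
satisfies $f'(1)=f'(2)=0$. But $f''(s)=-\tr\bigl((Q_s^{-1}(q_x-q_y))^2\bigr)$ is negative unless $q_x=q_y$. So all the forms $q_x$ are equal to one form $q$, which is positive definite since $Q_0=2ge\,q$.

Fix a $q$-orthonormal basis of $T_tT$, and let $v_1,\dots,v_e$ be the corresponding normal velocities. They have constant length $1$. The vectors $r^{-1/2}(v_j(x_1),\dots,v_j(x_r))$ form an orthonormal basis of the last summand of \eqref{eq:image}.

\subsection{The velocity is tangent to the trace}

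Let $b\in\sZ$ act on the first factor, and by $0$ on the others. For $r=m$ and $r=m+1$, Corollary~\ref{cor:trace} shows that
\[
\tr(b\,\Pi_{N_x})+\frac1r\sum_{j=1}^e\langle b\,v_j(x),v_j(x)\rangle
\]
is independent of $\tau$, $t$ and $x$. Here $\Pi_{N_x}$ is the orthogonal projection onto $N_x$. Subtract these two expressions and extend by linearity to $\sZ\otimes\R$. For each $\sigma$, we find that
\begin{equation}\label{eq:rho}
\rho_\sigma=\sum_{j=1}^e\Vert p_\sigma v_j(x)\Vert^2\quad\text{is independent of $\tau$, $t$ and $x$.}
\end{equation}

Suppose that $\sigma$ factors through the field $\sZ_1$ attached to an isotypic factor $A_1$ of $A^{nt}$. As $A_1$ is not isotrivial along the fibers of $\sX\to T$, its Kodaira--Spencer map relative to $T$ is non-zero. This map is defined over $F$ and commutes with $\sZ_1$. The de Rham homology of $A_1$ is the sum of the eigenspaces of $\sZ_1$, indexed by the embeddings $\varphi\colon\sZ_1\to F$. So the Kodaira--Spencer map is non-zero on the eigenspace of some $\varphi$.

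Choose $\tau$ with $\tau\circ\varphi=\sigma$. For this $\tau$, the Hodge structure on $p_\sigma V$ is not locally constant on $X_t$, since $t$ is generic. Proposition~\ref{pro:velocity} gives $\rho_\sigma=0$. By \eqref{eq:rho}, the same then holds for every $\tau$. This applies to all the $\sigma$ which belong to $A^{nt}$, so that
\[
v_j(x)\in\Lie A^t\qquad\text{for all $j$ and all $x\in X^+$.}
\]
From now on, $\tau$ and $t$ are fixed, and $A^t$ denotes the constant part of $\sA|_X$.

\subsection{Conclusion}

Let $p\in\sZ$ be the projection onto $A^t$. The trace comes from $T$, and its polarization is constant along the connected fibers of $\sX\to T$. Hence
\[
b(z_1,\dots,z_m)=(pz_2,pz_1,0,\dots,0)
\]
defines a symmetric rational endomorphism over $\sX^{[m]}$. The summands $N_{x_i}$ of \eqref{eq:image} contribute nothing to $\tr(b\Pi)$. So Corollary~\ref{cor:trace} says that
\[
\sum_{j=1}^e\operatorname{Re}\langle v_j(x_1),v_j(x_2)\rangle
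\]
is constant on $X^+\times X^+$. On the diagonal it equals $e$. As the $v_j$ are unit vectors, each of them is independent of $x$.

Thus $\alpha=\langle\cdot,v_1\rangle$ is a non-zero invariant holomorphic $1$-form on $A^t$. Let $\psi\colon X\to A^t$ be the morphism obtained by applying to $P$ a non-zero multiple of $p$ which lies in $\End(A)$. The image of $d\psi_x$ is $pN_x$, which is orthogonal to $v_1$. Hence $\psi^*\alpha=0$. By (P2), $\psi(X)$ lies in no translate of a proper abelian subvariety of $A^t$. So the map $(x_i)\mapsto\sum_i\psi(x_i)$ from $X^r$ to $A^t$ is dominant for $r$ large, and yet it pulls $\alpha$ back to $0$. This contradiction proves Proposition~\ref{pro:notsmall}. \qed

\section{Proof of Theorems A and B}

\subsection{The general member of a family}

\begin{pro}\label{pro:family}
Let $\sX\to T$ be a primitive family. There are a dense open subset $T^o\subset T$ and a constant $c>0$ such that the conclusion of Theorem~A holds for $X_t$, for every function field $K$ and every $t\in T^o(\Kb)$. If $e\geq 1$, they can be chosen so that the conclusion of Theorem~B(2) holds for $X_t$, for every $t\in T^o(\Qb)$.
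\end{pro}

\begin{proof}
Set $m=2ge+4$. Put $\kappa=0$ over function fields, and $\kappa=1$ over $\Qb$. There are a dense open subset $U\subset\sX^{[m]}$ and a constant $c_0>0$ such that
\begin{equation}\label{eq:final}
\sum_{i=1}^m\hh(x_i)\geq c_0\Bigl(\kappa+h(X_t)+\sum_{i=1}^mh(x_i)\Bigr)\qquad\text{for }(t,x_1,\dots,x_m)\in U.
\end{equation}
Over function fields, this follows from Propositions~\ref{pro:nondeg} and~\ref{pro:height}(1), applied with the Segre embedding. Over $\Qb$, Proposition~\ref{pro:notsmall} bounds the left-hand side from below by some $\epsilon>0$ on a dense open set, and we take a suitable convex combination of this bound with Proposition~\ref{pro:height}(2).

Choose a multihomogeneous form $f(t;x_1,\dots,x_m)$ over $\Qb$ which vanishes on $\sX^{[m]}\setminus U$ but not on $\sX^{[m]}$. Let $T^o$ be a dense open set of parameters $t$ for which $f(t;\cdot)$ does not vanish identically on $X_t^m$. Take $c\leq c_0/m$ such that $1/c$ exceeds all the degrees of $f$.

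Fix $t\in T^o$, and let $\Sigma$ be the set of $x\in X_t$ with $\hh(x)<c(\kappa+h(x)+h(X_t))$. By \eqref{eq:final}, $f(t;\cdot)$ vanishes on $\Sigma^m$. Among the points of $X_t^m$ where it does not vanish, choose one with as many coordinates in $\Sigma$ as possible. Some coordinate is not in $\Sigma$. Let this coordinate vary and keep the others fixed. We get a form of degree at most $1/c$ which vanishes on $\Sigma$ but not on $X_t$.
\end{proof}

\subsection{The general case}

The irreducible subvarieties of $\Ag_g$ of degree at most $D$, over any algebraically closed extension of $\Qb$, are parametrized by a constructible subset of a finite union of Chow varieties over $\Qb$. Every variety contained in this set has a dense open subset which is the base of a family. By Lemma~\ref{lem:generic}, Proposition~\ref{pro:family} and noetherian induction, we can partition the set into finitely many families $T$ of two kinds. Those of the first kind have no primitive member. Those of the second kind are primitive and satisfy Proposition~\ref{pro:family} with $T^o=T$. The smallest of their constants $c$ proves Theorem~A.

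Over $\Qb$, no member of a positive dimensional family of the second kind is small. The remaining families of the second kind are finitely many points, which proves Theorem~B(1). If one of these finitely many varieties is not small, then $\hh\geq\epsilon$ on a dense open subset of it. It is non-degenerate by Theorem~\ref{thm:gao}, so Proposition~\ref{pro:height}(2) gives the required gap after decreasing $c$. This proves Theorem~B(2). \qed

\subsection{The corollaries}\label{par:corollaries}

\begin{proof}[Proof of Corollary~\ref{cor:geometric}]
Take $C$, $X'$ and $X''$ as in Lemma~\ref{lem:reduction}. Both quotients are small, by Section~\ref{par:small}. The point $X''$ has height $0$, so by \cite[Chapter 6, Theorem 5.4]{Lang} a non-zero multiple of it is a $\bk$-point of the $\Kb/\bk$-trace of $A''$. Since it generates $A''$, the pair $(A'',X'')$ is defined over $\bk$. If $A'\neq0$, Theorem~A gives $h(X')=0$, so $X'$ is defined over $\bk$ too. Hence so is $X_C$.
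\end{proof}

Suppose that $X$ is a small subvariety of an abelian variety over $\Kb$. After translation by a torsion point, $X$ is generating in some abelian subvariety $A_1$. Here $\delta(C)\geq\dim X$, with equality exactly when $X+C=X$. By the corollary, $X$ is the preimage of a constant subvariety of a constant quotient $A_1/C$. So the original $X$ is the sum of a torsion coset and of a subvariety of the trace defined over $\bk$. This is Theorem~A of \cite{CGHX}.

Now let $X$ be a counterexample to the relative Bogomolov conjecture over $\Qb$, and apply Lemma~\ref{lem:reduction}. We have $C\neq A$, because $\delta(C)\leq\dim X<g$. The generating point $X''$ has height $0$, so it is torsion and $A''=0$. Thus $X_C$ is primitive and small. This proves the equivalence stated before Theorem~B.

\begin{proof}[Proof of Corollary~\ref{cor:arithmetic}]
By noetherian induction, it is enough to treat the general member of a family $\sX\to T$ with $d<g$. If the generic fiber is not generating, neither is the general member, by the proof of Lemma~\ref{lem:generic}. Otherwise, apply Lemma~\ref{lem:reduction} to the generic fiber; again $C\neq A$.

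If $A''\neq 0$, the general member has a quotient which is a point of a non-zero abelian variety. So it cannot be both generating and small. If $A''=0$, the quotient by $C$ of the generic fiber is primitive. After an \'etale base change, we get a dominant morphism from $T$ to the base $T'$ of a primitive family, which sends a general $t$ to a quotient of $X_t$. If $\dim T'\geq 1$, the general member is not small, by Proposition~\ref{pro:family}. If $T'$ is a point, we add the corresponding variety to the finite set.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Andre} Y. Andr\'e, \emph{Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part}, Compositio Math. 82 (1992).

\bibitem{ACZ} Y. Andr\'e, P. Corvaja, U. Zannier, \emph{The Betti map associated to a section of an abelian scheme}, Invent. Math. 222 (2020).

\bibitem{CGHX} S. Cantat, Z. Gao, P. Habegger, J. Xie, \emph{The geometric Bogomolov conjecture}, Duke Math. J. 170 (2021); arXiv:1809.00848.

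\bibitem{Deligne} P. Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES 40 (1971).

\bibitem{DM} L. DeMarco, N. M. Mavraki, \emph{Variation of canonical height and equidistribution}, Amer. J. Math. 142 (2020).

\bibitem{DGH1} V. Dimitrov, Z. Gao, P. Habegger, \emph{Uniformity in Mordell--Lang for curves}, Ann. of Math. 194 (2021).

\bibitem{DGH2} V. Dimitrov, Z. Gao, P. Habegger, \emph{A consequence of the relative Bogomolov conjecture}, J. Number Theory 230 (2022); arXiv:2009.08505.

\bibitem{Gao} Z. Gao, \emph{Generic rank of Betti map and unlikely intersections}, Compositio Math. 156 (2020); arXiv:1810.12929.

\bibitem{GGK} Z. Gao, T. Ge, L. K\"uhne, \emph{The uniform Mordell--Lang conjecture}, arXiv:2105.15085.

\bibitem{GH1} Z. Gao, P. Habegger, \emph{Heights in families of abelian varieties and the geometric Bogomolov conjecture}, Ann. of Math. 189 (2019).

\bibitem{GH2} Z. Gao, P. Habegger, \emph{The relative Manin--Mumford conjecture}, arXiv:2303.05045.

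\bibitem{Gubler} W. Gubler, \emph{The Bogomolov conjecture for totally degenerate abelian varieties}, Invent. Math. 169 (2007).

\bibitem{Hultberg} N. Hultberg, \emph{New gap principle for semiabelian varieties using globally valued fields}, arXiv:2601.04972.

\bibitem{JX} Z. Ji, J. Xie, \emph{A proof of DAO}, arXiv:2612.28537.

\bibitem{Kuhne1} L. K\"uhne, \emph{Equidistribution in families of abelian varieties and uniformity}, arXiv:2101.10272.

\bibitem{Kuhne2} L. K\"uhne, \emph{The relative Bogomolov conjecture for fibered products of elliptic curves}, arXiv:2103.06203.

\bibitem{Lang} S. Lang, \emph{Fundamentals of Diophantine geometry}, Springer, 1983.

\bibitem{Laz} R. Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.

\bibitem{LLY} A. Lin, F. Lu, J. W. Yap, \emph{Uniform height gaps in arbitrary characteristics}, arXiv:2610.11905.

\bibitem{MS} N. M. Mavraki, H. Schmidt, \emph{On the dynamical Bogomolov conjecture for families of split rational maps}, Duke Math. J. 174 (2025).

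\bibitem{Mok} N. Mok, \emph{Aspects of K\"ahler geometry on arithmetic varieties}, Proc. Sympos. Pure Math. 52, Part 2 (1991).

\bibitem{SZ} J. Steenbrink, S. Zucker, \emph{Variation of mixed Hodge structure I}, Invent. Math. 80 (1985).

\bibitem{XY} J. Xie, X. Yuan, \emph{Geometric Bogomolov conjecture in arbitrary characteristics}, Invent. Math. 229 (2022).

\bibitem{Yamaki} K. Yamaki, \emph{Trace of abelian varieties over function fields and the geometric Bogomolov conjecture}, J. Reine Angew. Math. 741 (2018).

\bibitem{Yuan} X. Yuan, \emph{Arithmetic bigness and a uniform Bogomolov-type result}, arXiv:2108.05625.

\bibitem{YZ} X. Yuan, S.-W. Zhang, \emph{Adelic line bundles on quasi-projective varieties}, arXiv:2105.13587.

\bibitem{Zhang} S.-W. Zhang, \emph{Equidistribution of small points on abelian varieties}, Ann. of Math. 147 (1998).

\bibitem{ZhangICM} S.-W. Zhang, \emph{Small points and Arakelov theory}, Proceedings of the ICM (Berlin, 1998), Vol. II.

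\end{thebibliography}

\end{document}
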